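\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bM}{\mathbf M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
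\DeclareMathOperator{\WF}{WF}

\title{The spectrum of the frame flow on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the non-real spectrum of the generator of the frame flow, on explicit anisotropic Sobolev spaces, for all rank one locally symmetric spaces of dimension at least $3$. It fills a family of vertical lines, and we prove the optimal resolvent bound between them. For closed hyperbolic $3$-manifolds we find the whole spectrum and show that the lines are natural boundaries. In higher dimension, totally geodesic hypersurfaces create essential spectrum to the right of the first line.
\end{abstract}

\maketitle

\section{Introduction}

The long time behaviour of a hyperbolic system is governed by a discrete spectrum on anisotropic spaces of distributions \cite{GL,FS,DZ,DG}. For contact Anosov flows this spectrum is arranged in vertical bands, with a uniformly bounded resolvent in the gaps at high frequency \cite{FT}. For geodesic flows of closed hyperbolic manifolds it can be computed \cite{DFG}. This paper gives a corresponding description for a partially hyperbolic system, the frame flow.

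The frame flow of an oriented Riemannian manifold $\bM$ moves an oriented orthonormal frame by parallel transport along the geodesic tangent to its first vector. If $X$ is its generator, the resolvent
\[
R(\la)=(-X-\la)^{-1}=-\int_0^\infty e^{-\la t}e^{-tX}\,dt
\]
is bounded on $L^2$ for $\Re\la>0$. For closed hyperbolic $3$-manifolds, Guillarmou and K\"uster \cite[Theorem 1]{GK} continued it meromorphically to $\Re\la>-1$. The continuation maps a Hilbert space $\cH^{1,1}$ to a larger space $\cH^{1,0}$, losing one derivative in the fibres, and has norm $O(|\la|^3)$ at high frequency. They expected $R(\la)$ to be analytic, off the real axis, in all the strips between the lines $\Re\la=-1,-2,\dots$, and not to be meromorphic on these lines.

We work in the following generality. Let $G$ be the identity component of the isometry group of a rank one symmetric space $G/K$ of noncompact type, of dimension $d+1\ge3$ and maximal sectional curvature $-1$. Let $\Gamma\subset G$ be any torsion-free discrete subgroup, and put $\bM=\Gamma\backslash G/K$ and $F\bM=\Gamma\backslash G$. If $G=\mathrm{SO}_0(d+1,1)$, then $F\bM$ is the oriented frame bundle. Otherwise it is the holonomy subbundle, which the frame flow preserves. Let $2\rho$ be the volume entropy of $G/K$, so that $\rho=d/2$ in the real hyperbolic case, and set
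\[
\cL=\bigcup_{k\in\N_0}(-\rho-k+i\R).
\]

\begin{theo}\label{t1}
For each integer $N\ge1$ there is a Hilbert space $\cH^N$, with continuous inclusions $C_c^\infty(F\bM)\subset\cH^N\subset\cD'(F\bM)$, on which $(e^{-tX})_{t\geq 0}$ is a strongly continuous contraction semigroup. In the half-plane $\Re\la>-N$,
\begin{equation}\label{incl}
\cL\subset\Spec(-X)\subset\cL\cup(-N,0].
\end{equation}
For each $\delta>0$ there is $C$, depending only on $G,N,\delta$, such that
\begin{equation}\label{opt}
\|R(\la)\|_{\cH^N\to\cH^N}\le\frac{C}{\dist(\la,\cL)}\qquad\text{if }\Re\la\ge-N+\delta,\ |\Im\la|\ge1 .
\end{equation}
\end{theo}

The bound is optimal: by \eqref{incl}, the reverse inequality holds with $C=1$ whenever the line nearest to $\la$ lies in the half-plane.

When $\bM$ is compact, let $\Res$ be the union of the sets of Pollicott--Ruelle resonances of the geodesic flow on all the vector bundles associated with $F\bM\to S\bM$. These bundles are indexed by the irreducible representations of the structure group $M$, which we call $M$-types. A family of operators is \emph{finitely meromorphic} if it is meromorphic with polar parts of finite rank.

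\begin{theo}\label{t2}
Suppose that $\bM$ is compact. The following statements hold on $\cH^N$, in the half-plane $\Re\la>-N$.
\begin{enumerate}
\item One has $\Spec(-X)=\overline{\Res}$. The resonances are dense in $\cL$, and $R(\la):C^\infty(F\bM)\to\cD'(F\bM)$ has no meromorphic continuation across any point of $\cL$, from either side.
\item If $\bM$ is real hyperbolic, then $R(\la)$ is finitely meromorphic in $\Re\la>-1$. Its poles there are simple and are the numbers $\la_j=-\frac d2+\sqrt{\frac{d^2}4-\nu_j}$, where $\nu_j$ runs over the eigenvalues of the Laplacian $\Delta_\bM$ in $[0,d-1)$.
\item If $\dim\bM=3$, then $R(\la)$ is finitely meromorphic off $\cL$, and
\[
\Spec(-X)=\cL\cup\{0\}\cup\big\{-1-k\pm\sqrt{1-\nu}\ :\ k\in\N_0,\ \nu\in\Spec(\Delta_\bM)\cap(0,1)\big\}.
\]
\end{enumerate}
\end{theo}

For $d=2$ and $N=1$ this gives \cite[Theorem 1]{GK} on a single space, different from the spaces used there, with $O(|\la|^3)$ replaced by $O(1)$. It also confirms both expectations stated above.

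In dimension at least $4$ the first line is $\Re\la=-d/2$, and one might hope that $R(\la)$ is finitely meromorphic up to this line. That is false in general.

\begin{theo}\label{t3}
Let $\bM$ be a closed real hyperbolic manifold with $d\ge3$. Let $H\simeq\mathrm{SO}_0(d,1)$ be the identity component of the stabilizer of a hyperplane $\mathbb H^d\subset\mathbb H^{d+1}$, and suppose that $\Sigma=(\Gamma\cap H)\backslash\mathbb H^d$ is compact. If $0\le\beta<(d-2)/2$ and $\beta(d-1-\beta)$ is an eigenvalue of $\Delta_\Sigma$, then every neighbourhood of $-1-\beta$ contains resonances of infinitely many $M$-types. In particular, for $N>1+\beta$, the resolvent on $\cH^N$ is not finitely meromorphic near $-1-\beta$.
\end{theo}

The value $\beta=0$ is allowed as soon as $\bM$ contains a closed immersed totally geodesic hypersurface. So the half-plane in Theorem \ref{t2}(2) cannot be enlarged in any dimension.

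Since \eqref{opt} involves no loss, it yields estimates on the transfer operator in operator norm.

\begin{coro}\label{c4}
Let $t>0$. On $\cH^N$, the sets $\Spec(e^{-tX})$ and $\exp(t\Spec(-X))$ coincide in $\{|z|>e^{-Nt}\}$. If $\bM$ is closed and real hyperbolic, and $\Pi_j$ is the spectral projector at $\la_j$, then for every $\beta<1$
\[
\Big\|e^{-tX}-\sum_je^{t\la_j}\Pi_j\Big\|_{\cH^N\to\cH^N}\le C_\beta e^{-\beta t}.
\]
Thus $e^{-tX}$ is quasi-compact. If moreover $N\ge2$, and either $d=2$ or $\bM$ contains a closed immersed totally geodesic hypersurface, its essential spectral radius is exactly $e^{-t}$.
\end{coro}

The proof of \eqref{opt} uses the Casimir operator to express $R(\la)$ through $R(\la+1)$ and $R(\la+2)$. Deriving a differential equation for correlations from the Casimir operator is a classical idea, see Ratner \cite{Ra}, and representation theory gave the exponential mixing of these flows \cite{Mo}. The shift of $\la$ by horocyclic derivatives comes from Flaminio--Forni \cite{FF} and Dyatlov--Faure--Guillarmou \cite{DFG}. K\"uster and Weich \cite{KW} used it to prove that $\Res\subset\cL\cup\R$, one bundle at a time. Our norms are an $L^2$ variant of those of Gou\"ezel--Liverani \cite{GL}. The point is that in these norms the recursion loses nothing, uniformly in the bundle.

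To put $\cL$ in the spectrum we construct approximate eigenfunctions on a weak unstable leaf, in the spirit of Mather's localization argument (see \cite{ChL}). For $d=2$, related information on the density of the automorphic spectrum comes from the trace formula \cite{DM}. The case $\beta=0$ of Theorem \ref{t3} is a spectral counterpart of Millson's theorem \cite{Mi} that a totally geodesic hypersurface produces first cohomology with coefficients in harmonic polynomials of every degree.

For geometrically finite hyperbolic manifolds, the top of the spectrum is studied in \cite{EO,KKS}. In variable negative curvature, rapid mixing of ergodic frame flows is treated by Ceki\'c--Lefeuvre \cite{CL}, and exponential mixing has recently been proved by Wu \cite{Wu}. Our method needs the local symmetry and says nothing in that setting. We also leave open the full determination of the real spectrum in $(-d/2,-1]$ for real hyperbolic manifolds with $d\ge3$.

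\section{Setup and notation}

\subsection{The Lie algebra and its Casimir operator}
Elements of $\fg=\operatorname{Lie}(G)$ act on $F\bM$ as left invariant vector fields. The frame flow is right multiplication by $a_t=\exp(tX)$, and
\[
\fg=\fn^-\oplus\fm\oplus\R X\oplus\fn^+ .
\]
Here $\fm$ is the Lie algebra of the centralizer $M$ of $X$ in $K$. Since $d\ge2$, the compact group $M$ is connected and $\fm\neq0$. The stable and unstable directions are $\fn^+$ and $\fn^-$, with groups $N^\pm$.

Let $\vartheta$ be the Cartan involution and $\mathsf B$ the multiple of the Killing form with $\mathsf B(X,X)=1$. Choose bases $U_1^\pm,\dots,U_d^\pm$ of $\fn^\pm$ with $U_j^-=-\vartheta U_j^+$ and
\[
[X,U_j^\pm]=\pm\alpha_jU_j^\pm,\qquad \alpha_j\in\{1,2\},\qquad \mathsf B(U_i^+,U_j^-)=2\delta_{ij}.
\]
Then $[U_j^+,U_j^-]=2\alpha_jX$ and $\sum\alpha_j=2\rho\ge d$. The group $M$ acts on $\fn^\pm$ by an orthogonal matrix $(c_{ij}(m))$. For a word $J=(j_1,\dots,j_l)$ we write $U_J^\pm=U_{j_1}^\pm\cdots U_{j_l}^\pm$ and $|J|=l$.

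Put $P=-X$ and $T_t=e^{tP}$, so that
\begin{equation}\label{comm}
U_j^\pm T_t=e^{\pm\alpha_jt}\,T_tU_j^\pm .
\end{equation}
Let $\Omega$ and $\Omega_M\ge0$ be the Casimir operators of $\fg$ and $\fm$ defined by $\mathsf B$. Then
\begin{equation}\label{cas}
D:=\Omega-\Omega_M=P^2+2\rho P+\sum_jU_j^+U_j^- .
\end{equation}
In the real hyperbolic case all $\alpha_j=1$, the $\fn^\pm$ are abelian, and $\fm$ is spanned by elements $R_{ij}=-R_{ji}$ with
\begin{equation}\label{real}
[U_i^+,U_j^-]=2\delta_{ij}X+2R_{ij},\qquad[R_{ij},U_k^\pm]=\delta_{jk}U_i^\pm-\delta_{ik}U_j^\pm .
\end{equation}

Let $\cS$ be the space of smooth vectors in $L^2(F\bM)$ and $\cS'\subset\cD'$ its dual. Pairings $\langle\cdot,\cdot\rangle$ are bilinear. We use two standard facts about unitary representations of a Lie group.
\begin{itemize}
\item A symmetric central element of the enveloping algebra is essentially self-adjoint on the smooth vectors, and its closure commutes with the group \cite{NS}.
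\item If $Y_1,\dots,Y_n$ is a basis of the Lie algebra and $q\in\N_0$, the domain of $(1-\sum Y_i^2)^{q/2}$ is the space of $C^q$ vectors. The two norms are equivalent, with constants independent of the representation \cite{Ne,Go}.
\end{itemize}

\subsection{Anisotropic Sobolev spaces}
Put $E_\alpha=-\sum_{\alpha_j=\alpha}(U_j^+)^2$ for $\alpha=1,2$, and $E=E_1+E_2$. The operators $E_1,E_2$ commute with $M$. They also commute with each other, since the $U_j^+$ with $\alpha_j=2$ are central in $\fn^+$. Let $W^s\subset\cS'$ be the Sobolev space along the stable leaves, with norm
\[
\|f\|_s=\|(1+E)^{s/2}f\|_{L^2}.
\]
For $q\in\N_0$, the norm $\|f\|_q$ is equivalent to $\sum_{|J|\le q}\|U_J^+f\|_{L^2}$. By duality, $U_j^+:W^{-q}\to W^{-q-1}$ is bounded. From \eqref{comm},
\begin{equation}\label{scale}
T_{-t}ET_t=e^{2t}E_1+e^{4t}E_2\ge e^{2t}E\qquad(t\ge0).
\end{equation}

For $0\le p\le N$ define the Hilbert space $\cH^{p,N}$ of all $f\in\cS'$ for which
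\[
\|f\|_{p,N}^2:=\sum_{|J|\le p}\|U_J^-f\|_{-N}^2<\infty ,
\]
and set $\cH^N=\cH^{N,N}$. The inclusions $\cS\subset\cH^{p,N}\subset\cS'$ are continuous. By \eqref{comm} and \eqref{scale}, $(T_t)_{t\ge0}$ is a strongly continuous contraction semigroup on $\cH^{p,N}$. Its generator is $P$ with its maximal domain, and
\begin{equation}\label{triv}
\|R(\la)\|\le1/\Re\la\qquad(\Re\la>0).
\end{equation}

The group $M$ acts unitarily on $W^s$ and on $\cH^{p,N}$, and commutes with $P$. The spectral projectors of $\Omega$ commute with $G$. For a bounded Borel set $I\subset\R$ and a finite set $\Xi$ of $M$-types, let $\Pi_{I,\Xi}$ be the product of $\mathbf 1_I(\Omega)$ and the projector onto the types in $\Xi$. It is an orthogonal projector on all these spaces, and we call its range a \emph{block}.

Each space is the orthogonal sum of the blocks with $I=[k,k+1)$, $k\in\mathbb Z$, and $\Xi$ a single type. On a block of $W^s$, the operator $D$ is bounded and self-adjoint, with finite spectrum if $I$ is a point. Finally, $U_j^-$ maps the block $(I,\Xi)$ of $\cH^{p,N}$ into a block $(I,\Xi')$ of $\cH^{p-1,N}$.

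\section{Resolvent estimates}

\subsection{High stable frequencies}
We first recover the $W^{-N}$ norm of $R(\la)f$ from a weaker norm. Let $A=\mathbf 1_{[0,1]}(E)$, which is bounded from $W^{-N-1}$ to $W^{-N}$.

\begin{lemma}\label{radial}
There is a holomorphic family $Q(\la)$ of operators on $W^{-N}$ in $\Re\la>-N$, uniformly bounded in $\Re\la\ge-N+\delta$, such that for $\Re\la>0$, $f\in W^{-N}$ and $u=R(\la)f$,
\begin{equation}\label{rad}
u=Q(\la)\Big(e^{-\la}T_1Au-\int_0^1e^{-\la t}T_tf\,dt\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{scale}, $T_1$ preserves the range of $1-A$. Hence $(T_1(1-A))^k=T_k(1-A)$ for $k\ge1$, and the norm of this operator on $W^{-N}$ is at most
\[
\sup_{r>1}\Big(\frac{1+r}{1+e^{2k}r}\Big)^{N/2}\le2^{N/2}e^{-Nk}.
\]
So $Q(\la)=(1-e^{-\la}T_1(1-A))^{-1}$ is given by its Neumann series. Formula \eqref{rad} follows from $u=e^{-\la}T_1u-\int_0^1e^{-\la t}T_tf\,dt$.
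\end{proof}

\subsection{The recursion}

\begin{prop}\label{key}
Let $0\le p\le N$. For each block $(I,\Xi)$ of $\cH^{p,N}$ there is a compact set $Z\subset\R\cup\cL$ such that $\{\Re\la>-p\}\setminus Z$ lies in the resolvent set of $P$ on the block. If $I$ is a point, then $Z$ can be taken finite and $R(\la)$ is meromorphic in $\Re\la>-p$. For $\Re\la\ge-p+\delta$ and $\la\notin\R\cup\cL$,
\begin{equation}\label{keyb}
\|R(\la)\|\le C\big(1+|\Im\la|^{-1}\big)^p\big(1+\dist(\la,\cL)^{-1}\big),
\end{equation}
where $C$ depends only on $G,N,\delta$.
\end{prop}

\begin{proof}
We use induction on $p$. The case $p=0$ is \eqref{triv}. Let $p\ge1$, let $f$ be in the block, and suppose first that $\Re\la>0$. Put $u=R(\la)f$. By \eqref{comm},
\begin{equation}\label{shift}
U_j^-u=R(\la+\alpha_j)U_j^-f .
\end{equation}
Put $g=R(\la+N+1)f$, so that $Pg=f+(\la+N+1)g$ and $u=g-(N+1)R(\la)g$. By \eqref{cas},
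\[
D-\la(\la+2\rho)=(P+\la+2\rho)(P-\la)+\sum_jU_j^+U_j^- .
\]
Apply this to $R(\la)g$, and use \eqref{shift} with $g$ in place of $f$. Whenever $\la(\la+2\rho)$ is not in the spectrum of $D$ on the block, we obtain in $W^{-N-1}$
\begin{equation}\label{rec}
\begin{split}
u=g-(N+1)\big(D-\la(\la+2\rho)\big)^{-1}\Pi_{I,\Xi}\Big(&f+(2\la+2\rho+N+1)g\\
&+\sum_jU_j^+R(\la+\alpha_j)U_j^-g\Big).
\end{split}
\end{equation}

\emph{Continuation.} Let $Z'$ be the set given by the induction hypothesis for the block $(I,\Xi')$ of $\cH^{p-1,N}$. Let $Z$ be the union of the sets $Z'-\alpha_j$ and of the set of $\la$ for which $\la(\la+2\rho)$ is in the spectrum of $D$ on the block. Since $\la(\la+2\rho)$ is real only if $\la\in\R$ or $\Re\la=-\rho$, the set $Z$ is a compact subset of $\R\cup\cL$. In particular $\{\Re\la>-p\}\setminus Z$ is connected.

On this set, \eqref{rec} continues $u$ holomorphically in $W^{-N-1}$. Then \eqref{rad} continues it in $W^{-N}$, and \eqref{shift} continues each $U_j^-u$ in $\cH^{p-1,N}$. So $R(\la)$ continues holomorphically as a bounded operator on the block of $\cH^{p,N}$. It remains the inverse of $P-\la$, by analytic continuation of the identities that say so. If $I$ is a point, the same formulas show that the continuation is meromorphic, with finitely many poles.

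\emph{The estimate.} By \eqref{triv} we may assume $-p+\delta\le\Re\la\le1$. We have $\|g\|_{p,N}\le\|f\|_{p,N}$. Since $D$ is self-adjoint,
\[
\big\|(D-\la(\la+2\rho))^{-1}\big\|\le\frac1{2|\Im\la|\,|\Re\la+\rho|}.
\]
The factor $|\Im\la|^{-1}$ cancels the growth of $2\la+2\rho+N+1$ in \eqref{rec}. Write $\mu(\la)=\max_j\|R(\la+\alpha_j)\|$, the norms being taken on the block $(I,\Xi')$ of $\cH^{p-1,N}$. Then
\[
\|u\|_{-N-1}\le C\big(1+|\Im\la|^{-1}\big)\big(1+|\Re\la+\rho|^{-1}\big)(1+\mu(\la))\|f\|_{p,N}.
\]
By \eqref{rad} and \eqref{shift}, the same bound holds for $\|u\|_{p,N}$. By induction,
\[
\mu(\la)\le C\big(1+|\Im\la|^{-1}\big)^{p-1}\big(1+\dist(\la,\cL-1)^{-1}\big).
\]
One of the numbers $|\Re\la+\rho|$ and $\dist(\la,\cL-1)$ is at least $1/2$, and the smaller one equals $\dist(\la,\cL)$. This proves \eqref{keyb}.
\end{proof}

The constant in \eqref{keyb} does not depend on the block, so the estimate holds on all of $\cH^N$. Together with \eqref{triv}, this proves \eqref{opt} and the second inclusion in \eqref{incl}.

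\section{The spectrum on the vertical lines}

In this section we prove the first inclusion in \eqref{incl}. Let $B=\{na_s:n\in N^-,\ s\in\R\}$, with left Haar measure $db=e^{2\rho s}dn\,ds$. Multiplication maps $B\times M\times N^+$ diffeomorphically onto an open subset of $G$, on which the Haar measure is $db\,dm\,dn$.

\subsection{Measures on a weak unstable leaf}

\begin{lemma}\label{generic}
There is $x\in G$ such that, for each $\gamma\in\Gamma\setminus\{1\}$, the set of $b\in B$ with $x^{-1}\gamma xb\in BN^+$ has measure zero.
\end{lemma}

\begin{proof}
Identify $G$ with its adjoint group. The set $S=BN^+$ is the image of $\R^d\times(0,\infty)\times\R^d$ under a rational map. Its Zariski closure $\overline S$ therefore has dimension at most $2d+1<\dim G$.

Fix $\gamma\ne1$, and suppose that $x^{-1}\gamma xb\in S$ for $(x,b)$ in a set of positive measure. Since $SN^+=S$, a polynomial vanishing on $S$ vanishes at $x^{-1}\gamma xbn$ for $(x,b,n)$ in a set of positive measure. By analyticity it does so for all $(x,b,n)$. Thus every conjugate $g$ of $\gamma$ satisfies $gS\subset\overline S$, and hence $g\overline S=\overline S$.

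The stabilizer of $\overline S$ in $G$ is then a closed subgroup containing a nontrivial conjugacy class. It equals $G$, because $G$ is connected and simple with trivial centre. This gives $G\subset\overline S$, which is absurd. The lemma follows from Fubini's theorem, as $\Gamma$ is countable.
\end{proof}

Fix such an $x$. For $\phi\in C_c^\infty(B)$ and $\psi\in C^\infty(M)$, define a compactly supported measure $f[\phi,\psi]$ on $F\bM$ by
\[
\langle f[\phi,\psi],\theta\rangle=\int_B\int_M\phi(b)\psi(m)\theta(\Gamma xbm)\,dm\,db .
\]
Integration by parts gives, for $Y\in\fm$,
\begin{equation}\label{act}
\begin{gathered}
Xf[\phi,\psi]=f[(X+2\rho)\phi,\psi],\qquad Yf[\phi,\psi]=f[\phi,Y\psi],\\
U_j^-f[\phi,\psi]=\sum_if[U_i^-\phi,c_{ij}\psi].
\end{gathered}
\end{equation}
The next lemma says that the returns of the leaf near itself are invisible when $\psi$ has small support. Norms of $\phi$ and $\psi$ are $L^2$ norms.

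\begin{lemma}\label{leaf}
Let $q>d/2$ be an integer. There are $c,C>0$ with the following property. For each $\phi\in C_c^\infty(B)$ there is a neighbourhood $O$ of $1$ in $M$ such that
\[
c\|\phi\|\|\psi\|\le\|f[\phi,\psi]\|_{-q}\le C\|\phi\|\|\psi\|\qquad\text{whenever }\supp\psi\subset O .
\]
\end{lemma}

\begin{proof}
Fix a compact neighbourhood $V$ of $1$ in $N^+$, and put $\Phi(b,m,n)=\Gamma xbmn$. The Sobolev inequality on $N^+$ reads
\begin{equation}\label{sob}
|\theta(z)|^2\le C\int_V\sum_{|J|\le q}|U_J^+\theta(zn)|^2dn .
\end{equation}
If $\Phi$ is at most $\ell$-to-one on $\supp\phi\times\supp\psi\times V$, then \eqref{sob} and Cauchy--Schwarz give
\begin{equation}\label{up}
\|f[\phi,\psi]\|_{-q}\le C\sqrt\ell\,\|\phi\|\|\psi\| .
\end{equation}
If $\ell=1$, test $f[\phi,\psi]$ against the pushforward by $\Phi$ of $\overline{\phi(b)\psi(m)}\kappa(n)$, where $\kappa$ is a fixed smooth function supported in $V$ with $\kappa(1)=1$. The pairing is $\|\phi\|^2\|\psi\|^2$, and the test function has $W^q$ norm at most $C\|\phi\|\|\psi\|$. So the lower bound holds in this case.

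For general $\phi\neq0$, let $\ell$ bound the multiplicity of $\Phi$ on $\supp\phi\times M\times V$. Consider the set of $b\in\supp\phi$ such that $x^{-1}\gamma xbV$ meets $(\supp\phi)V$ for some $\gamma\ne1$. Only finitely many $\gamma$ are involved, so this set is compact, and it has measure zero by Lemma \ref{generic}.

Given $\eta>0$, we can therefore use a smooth cutoff to write $\phi=\phi_1+\phi_2$, where $\phi_1$ vanishes near this set and $\sqrt\ell\|\phi_2\|\le\eta\|\phi\|$. By compactness, $\Phi$ is injective on $\supp\phi_1\times O\times V$ when $O$ is small. Apply the case $\ell=1$ to $\phi_1$ and \eqref{up} to $\phi_2$. The lemma follows once $\eta$ is small compared with the constants of the injective case.
\end{proof}

\subsection{Approximate eigenfunctions}
The algebra $\fm$ acts nontrivially on the eigenspace $\alpha_j=1$ of $\fn^+$, since this space and its opposite generate $\fg$. The action is skew-symmetric. By invariance of $\mathsf B$, we can thus number the basis so that $\alpha_1=\alpha_2=1$ and
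\[
Y_0:=[U_2^-,U_1^+]\in\fm\setminus\{0\}.
\]

Let $k\in\N_0$. By the Poincar\'e--Birkhoff--Witt theorem, $U_J^-(U_1^+)^k$ is a sum of terms
\begin{equation}\label{pbw}
U_{J'}^+Y_1\cdots Y_l\,L,\qquad Y_i\in\fm,\quad|J'|+l\le k,
\end{equation}
with $L$ in the enveloping algebra of $B$. Indeed, $\fn^-$ is a subalgebra, so reordering does not increase the number of letters outside $\fn^-$. Moreover,
\begin{equation}\label{pbw2}
(U_2^-)^k(U_1^+)^k=k!\,Y_0^k+\text{terms \eqref{pbw} with }l\le k-1 .
\end{equation}
To see this, give weight $1$ to letters in $\fm$ and weight $1/2$ to all other letters. Reordering does not increase the weight, so a term with $l=k$ contains no other letter. Such terms arise by pairing each $U_2^-$ with one $U_1^+$, which can be done in $k!$ ways.

\begin{proof}[End of the proof of Theorem \ref{t1}]
Let $\la=-\rho+ir$ with $r\in\R$, and suppose $\rho+k<N$. We show that $\la-k$ is in the spectrum. Choose $\chi\in C_c^\infty((1,2))$ and $\zeta\in C_c^\infty(N^-)$ of unit $L^2$ norm. For $\tau\ge1$ put
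\[
\phi_\tau(na_s)=\tau^{-1/2}\chi(s/\tau)\,e^{-(\rho+ir)s}\zeta(n),
\]
and define $\widetilde\phi_\tau$ in the same way with $\chi'$ in place of $\chi$. Then $\|\phi_\tau\|=1$.

In the coordinates $(n,s)$, the field $X$ is $\partial_s$, and $U_j^-$ is $e^{-\alpha_js}$ times a fixed vector field on $N^-$. Since $s>0$ on the supports, each left invariant derivative of $\phi_\tau$ or $\widetilde\phi_\tau$ is bounded in $L^2(B)$ uniformly in $\tau$.

Choose $0\ne\psi_0\in C_c^\infty(\fm)$, and put $\psi_\eps(\exp Y)=\eps^{-\dim M/2}\psi_0(Y/\eps)$. Its derivatives of order $l$ are $O(\eps^{-l})$ in $L^2(M)$, and $\|Y_0^k\psi_\eps\|\ge c\eps^{-k}$ for small $\eps$. Set
\[
F=(U_1^+)^kf[\phi_\tau,\psi_\eps].
\]
By \eqref{act} and $PU_1^+=U_1^+(P-1)$,
\[
(P-\la+k)F=-\tau^{-1}(U_1^+)^kf[\widetilde\phi_\tau,\psi_\eps].
\]

Apply Lemma \ref{leaf} with $q=N-k>d/2$ and use \eqref{act}. A term \eqref{pbw}, applied to $f[\phi_\tau,\psi_\eps]$ or $f[\widetilde\phi_\tau,\psi_\eps]$, then has $W^{-N}$ norm at most $C\eps^{-l}$, provided $\eps$ is small depending on $\tau$. The constant $C$ does not depend on $\tau$. So $F$ is in the domain of $P$, and
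\[
\|(P-\la+k)F\|_{N,N}\le C\tau^{-1}\eps^{-k}.
\]
On the other hand, \eqref{pbw2} and the lower bound in Lemma \ref{leaf} give, for small $\eps$,
\[
\|F\|_{N,N}\ge\|(U_2^-)^kF\|_{-N}\ge c\eps^{-k},
\]
with $c>0$ independent of $\tau$. Letting $\tau\to\infty$ shows that $P-\la+k$ has no bounded inverse.
\end{proof}

\section{Compact quotients}

From now on $\bM$ is compact. Then $\cS=C^\infty(F\bM)$, and $L^2(F\bM)$ is a discrete sum of irreducible representations. Hence $\cH^N$ is the orthogonal sum of the blocks $(\{\omega\},\{\sigma\})$, where $\omega$ is an eigenvalue of $\Omega$ and $\sigma$ is an $M$-type. In this section only these blocks are used.

\subsection{Resonances and the spectrum}
Let $E_u^*\subset T^*(F\bM)$ be the annihilator of $\fn^-\oplus\fm\oplus\R X$. Functions of type $\sigma$ correspond to sections of a vector bundle over $S\bM$, and the following holds \cite{DG}, \cite[Proposition 1.1]{KW}.

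The restriction of $R(\la)$ to smooth functions of type $\sigma$ has a finitely meromorphic continuation $R_\sigma(\la)$ to $\mathbb C$, with values in $\cD'$. The range of its residue at $\la$ is the space of \emph{generalized resonant states}: the distributions $u$ of type $\sigma$ with $\WF(u)\subset E_u^*$ and $(P-\la)^ju=0$ for some $j$. This space is zero unless $\la$ is a pole. By definition, $\Res$ is the union of the poles of all the $R_\sigma$.

\begin{lemma}\label{max}
Let $\Re\la_0>-N$. Suppose that, for a family of blocks, $R(\la)$ has no pole in a fixed disc around $\la_0$. Then $R(\la)$ is holomorphic near $\la_0$ on the closed sum of these blocks.
\end{lemma}

\begin{proof}
Put $z=\la-\la_0$ and take $r$ small. By \eqref{keyb}, on the circle $|z|=r$ we have
\[
\|R(\la)\|\le C|\Im z|^{-N}|\Re z|^{-1},
\]
uniformly over the blocks. On this circle, $|z^2-r^2|=2r|\Im z|$ and $|z^2+r^2|=2r|\Re z|$. The maximum principle for $(z^2-r^2)^N(z^2+r^2)R(\la)$ therefore gives a uniform bound on $R(\la)$ in $|z|\le r/2$.
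\end{proof}

\begin{lemma}\label{type}
On the subspace of $\cH^N$ of type $\sigma$, the resolvent is finitely meromorphic in $\Re\la>-N$ and extends $R_\sigma(\la)$. The generalized eigenvectors of $P$ there are exactly the generalized resonant states of type $\sigma$.
\end{lemma}

\begin{proof}
Let $u\in\cH^N$ have type $\sigma$, with $(P-\la)^ju=0$ and $\Re\la>-N$. For $|J|=N$, the distribution $U_J^-u\in W^{-N}$ is a generalized eigenvector whose eigenvalue has positive real part. It vanishes by \eqref{triv}. So $u$ is annihilated by $(P-\la)^j$, by each $(U_i^-)^N$, and by $\Omega_M$ minus a constant. Microlocal ellipticity gives $\WF(u)\subset E_u^*$, so $u$ is a generalized resonant state.

It follows that the poles given by Proposition \ref{key} have finite rank. It also follows that only finitely many blocks of type $\sigma$ have a pole in a given compact set. Lemma \ref{max} applies to the remaining blocks, which proves finite meromorphy. By uniqueness of continuation, $R(\la)=R_\sigma(\la)$ on smooth functions. Hence the range of each residue of $R_\sigma$ consists of generalized eigenvectors in $\cH^N$.
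\end{proof}

The two lemmas give the following criterion.
\begin{equation}\label{crit}
\parbox{0.85\textwidth}{$R(\la)$ is finitely meromorphic on $\cH^N$ near $\la_0$ if and only if some neighbourhood of $\la_0$ contains resonances of only finitely many $M$-types.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}(1)]
By Lemma \ref{type}, the resonances are the poles of the blocks. So $\overline{\Res}\subset\Spec(P)$, and Lemma \ref{max} gives the reverse inclusion. By \eqref{incl}, each line of $\cL$ is then the closure of the resonances that lie on it.

Suppose that $R(\la):C^\infty\to\cD'$ continued meromorphically from one side to a disc centred on $\cL$. On each type $\sigma$ the continuation would equal $R_\sigma(\la)$. Its poles would thus include all resonances in the disc, and these do not form a discrete set.
\end{proof}

\subsection{Spectral gap for real hyperbolic manifolds}
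We use the scalar quantum-classical correspondence \cite{DFG,GHW}. For $\la\notin-d-\N_0$, pushforward to $\bM$ is an isomorphism
\begin{equation}\label{qc}
\{u\in\cD'(S\bM):Pu=\la u,\ U_j^-u=0\text{ for all }j\}\longrightarrow\ker\big(\Delta_\bM+\la(\la+d)\big).
\end{equation}
Here distributions on $S\bM$ are viewed as $M$-invariant distributions on $F\bM$.

The elements $X,R_{12},U_1^\pm,U_2^\pm$ span a copy of $\mathfrak{so}(3,1)$. By \eqref{real}, the element
\[
\cC=U_1^+U_2^--U_2^+U_1^--2(P+1)R_{12}
\]
is symmetric and central in the enveloping algebra of this subalgebra. It therefore defines a self-adjoint operator on $L^2(F\bM)$, which commutes with
\[
\Lambda_0=\big(1-(U_1^+)^2-(U_2^+)^2\big)^{1/2}.
\]

\begin{proof}[Proof of Theorem \ref{t2}(2)]
Let $f$ be smooth with $R_{12}f=inf$ and $n\ne0$. For $\Re\la$ large, $R(\la)f$ is $C^2$, and \eqref{shift} gives
\[
\big(\cC+2in(\la+1)\big)R(\la)f=-2inf+U_1^+R(\la+1)U_2^-f-U_2^+R(\la+1)U_1^-f .
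\]
After applying $\Lambda_0^{-1}$, the right-hand side is holomorphic in $\Re\la>-1$ with values in $L^2$. There $2in(\la+1)$ is not real, so $\cC+2in(\la+1)$ is invertible. Thus $R(\la)f$ continues holomorphically to $\Re\la>-1$ in $\cD'$.

If $\sigma$ is nontrivial, then $R_{12}$ acts nontrivially in $\sigma$, since its conjugates span $\fm$. So the smooth functions of type $\sigma$ are spanned by $M$-translates of functions $f$ as above. Hence all resonances in $\Re\la>-1$ have trivial type, and \eqref{crit} gives finite meromorphy.

Let $u$ be an $M$-invariant generalized eigenvector in a block $\omega$, with eigenvalue $\la$ and $\Re\la>-1$. Then $U_j^-u=0$ by \eqref{triv}, and $(P^2+dP-\omega)u=0$ by \eqref{cas}. Since $\la\ne-d/2$, the number $\la$ is a simple root of this polynomial, and $Pu=\la u$. So the poles are simple, and \eqref{qc} identifies them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(3)]
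Here $d=2$, and the $M$-types are the weights $n\in\mathbb Z$ of $R_{12}$. Let $u\in\cH^N$ be an eigenvector of weight $n$, with eigenvalue $\la\notin\cL$ and $\Re\la>-N$.

The operators $U_1^-\pm iU_2^-$ raise the eigenvalue by $1$ and change the weight by $\pm1$. Applying them as often as possible, we obtain $v\ne0$ and $k<N$ with
\[
U_j^-v=0,\qquad Pv=(\la+k)v,\qquad R_{12}v=in'v,\qquad|n-n'|\le k .
\]
Then $\cC v=-2in'(\la+k+1)v$. Now $\cC$ is central for $G$, so it acts by a real scalar on each irreducible summand of $L^2$. Since $\Re\la+k+1\ne0$, it follows that $n'=0$. Thus $|n|<N$, and \eqref{crit} gives finite meromorphy off $\cL$. By \eqref{qc}, $\la+k=-1\pm\sqrt{1-\nu}$ with $\nu\in\Spec(\Delta_\bM)$. As $\la\notin\cL$, either $\la=0$ or $0<\nu<1$.

Conversely, $0$ and the numbers $-1\pm\sqrt{1-\nu}$ with $\nu\in\Spec(\Delta_\bM)\cap(0,1)$ are resonances by \eqref{qc}. Suppose that $u\ne0$ is a resonant state with $Pu=\la u$ and $\Re\la<0$. Each $U_j^+u$ is a sum of resonant states with eigenvalue $\la-1$. If all of them vanished, $u$ would be smooth by ellipticity, contradicting the skew-adjointness of $P$ on $L^2$. So $\la-1$ is a resonance too.
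\end{proof}

\subsection{Application to the transfer operator}

\begin{proof}[Proof of Corollary \ref{c4}]
We use the theorem of Gearhart and Pr\"uss \cite{Pr} for strongly continuous semigroups on Hilbert spaces. It states that $e^{t\la}\notin\Spec(T_t)$ if and only if $\la+\frac{2\pi i}{t}\mathbb Z$ lies in the resolvent set of $P$ and $R$ is bounded on this set. If $\Re\la>-N$ and the first condition holds, then $\la\notin\cL$ by \eqref{incl}, and the second condition follows from \eqref{opt}. This proves the first statement, for any $\Gamma$.

On the kernel of $\sum_j\Pi_j$, the resolvent is bounded in $\Re\la\ge-\beta$ for each $\beta<1$, by Theorem \ref{t2}(2) and \eqref{opt}. The same theorem then shows that the spectral radius of $T_t$ on this kernel is at most $e^{-t}$. This gives the norm estimate. The last statement follows from \eqref{incl} when $d=2$, and from Theorem \ref{t3}, proved below, when $d\ge3$.
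\end{proof}

\section{Totally geodesic hypersurfaces}

We now prove Theorem \ref{t3}. After a conjugation, the Lie algebra $\fh$ of $H$ is spanned by $X$, $U_j^\pm$ and $R_{ij}$ with $i,j<d$. The frame bundle $F\Sigma=(\Gamma\cap H)\backslash H$ is a compact embedded submanifold of $F\bM$.

\subsection{Quasimodes}
By \eqref{qc} for $\Sigma$, there is a distribution $w\ne0$ on $F\Sigma$, invariant under $M\cap H$, with
\[
Pw=-\beta w,\qquad U_j^-w=0\quad(j<d).
\]
Put $\la=-1-\beta$ and $n_y=\exp(yU_d^-)$. For $\chi\in C_c^\infty(\R)$ and $\psi\in C^\infty(M)$, define $u[\chi,\psi]\in\cD'(F\bM)$ by
\[
\langle u[\chi,\psi],\theta\rangle=\int_\R\int_M\chi(y)\psi(m)\,\big\langle w,\theta(\,\cdot\,n_ym)\big\rangle\,dm\,dy .
\]
Since $n_ya_t=a_tn_{e^ty}$ and $N^-$ is abelian, integration by parts gives
\begin{equation}\label{act2}
(P-\la)u[\chi,\psi]=-u[y\chi',\psi],\qquad U_j^-u[\chi,\psi]=u[\chi',c_{dj}\psi].
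\end{equation}

Fix $s$ with $\beta<s<(d-2)/2$. Fix also $\psi_0\in C_c^\infty(\fm)$ with $\psi_0\ge0$ and $\psi_0(0)>0$. In this section, $\psi_\eps\,dm$ is the image of $\psi_0(Y)\,dY$ under $Y\mapsto\exp(\eps Y)$, so that $\psi_\eps$ is bounded in $L^1(M)$.

\begin{lemma}\label{hyp}
For $N$ large enough, the following statements hold.
\begin{enumerate}
\item $u[\chi,\psi]\in W^{-N}$ for all $\chi$ and $\psi$.
\item If $0\notin\supp\chi$ and $e\in C^\infty(M)$, then $\|u[\chi,e\psi_\eps]\|_{-N}=O(\eps^{-s})$.
\item If $\chi(0)=1$ and $\supp\chi$ is close to $0$, then $\|u[\chi,\psi_\eps]\|_{-N}\ge c\,\eps^{1-d/2}$ for small $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The distribution $w$ transforms by a character of $B\cap H$. It therefore equals its own average against a suitable function in $C_c^\infty(B\cap H)$. The map $(b,y)\mapsto bn_y$ is a diffeomorphism from $(B\cap H)\times\R$ to $B$, so
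\[
\langle u[\chi,\psi],\theta\rangle=\langle w,\Theta|_{F\Sigma}\rangle,\qquad\Theta(z)=\int_B\int_M\Psi(b,m)\,\theta(zbm)\,dm\,db,
\]
for some $\Psi\in C_c^\infty(B\times M)$. Differentiate $\Theta$ along an element of $\fg$, and split the derivative according to the product $BMN^+$. The components along $B$ and $M$ can be moved onto $\Psi$, leaving only stable derivatives on $\theta$. Iterating, the usual Sobolev norm of order $N$ of $\Theta$ is at most $C\|\theta\|_N$. This proves (1).

(2) Let $y$ range over $\supp\chi$. From \eqref{real}, for $j<d$,
\begin{equation}\label{ad}
\Ad(n_y)U_j^+=U_j^+-2yR_{jd}+y^2U_j^-,\qquad\Ad(n_{-y})(U_j^+-y^2U_j^-)=U_j^++2yR_{jd}.
\end{equation}
The elements $U_j^+-y^2U_j^-$ and $R_{ij}$, with $i,j<d$, span the Lie algebra of a conjugate $K_y$ of $K\cap H$. Let $\Lambda_y=(1+\Omega_{K_y})^{1/2}$ on $L^2(F\Sigma)$, where $\Omega_{K_y}\ge0$ is the Casimir operator of $K_y$.

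We first show that $\Lambda_y^{-s}w$ is bounded in $L^2(F\Sigma)$, uniformly in $y$. Let $E_H=-\sum_{j<d}(U_j^+)^2$. By Lemma \ref{type} for $\Sigma$, the distribution $w$ lies in a negative Sobolev space of $E_H$. Since $T_{-t}E_HT_t=e^{2t}E_H$ and $T_tw=e^{-\beta t}w$,
\[
\|\mathbf 1_{[e^{2k},e^{2k+2})}(E_H)w\|_{L^2}=e^{\beta k}\|\mathbf 1_{[1,e^2)}(E_H)w\|_{L^2}.
\]
Hence $(1+E_H)^{-s/2}w\in L^2$.

By \eqref{cas}, $w$ is an eigendistribution of the Casimir operator $\Omega_H$ of $H$. The operator $2\Omega_{K_y}-\Omega_H$ is elliptic on $F\Sigma$. On a fixed eigenspace of $\Omega_H$ we therefore have
\[
\|(1+E_H)^{s/2}\varphi\|_{L^2}\le C\|\Lambda_y^s\varphi\|_{L^2},
\]
first for even integer exponents and then by interpolation. The projector onto this eigenspace commutes with $\Lambda_y$, and the claim follows by duality.

Next put $\theta_y=\theta(\,\cdot\,n_y)|_{F\Sigma}$. We claim that, for $N$ large,
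\begin{equation}\label{trace}
\int_{\supp\chi}\|\Lambda_y^s\theta_y\|_{L^2(F\Sigma)}^2\,dy\le C\|(1+\Omega_M)^{s/2}\theta\|_N^2 .
\end{equation}
The first formula in \eqref{ad}, together with $\Ad(n_y)U_d^+\in U_d^++\fh+\R U_d^-$, shows that
\[
\fg=\fh\oplus\R U_d^-\oplus\Ad(n_y)\fn^+\qquad(y\ne0).
\]
So $(z,y,n)\mapsto zn_yn$ is a local diffeomorphism from $F\Sigma\times(\R\setminus\{0\})\times N^+$ to $F\bM$. Now \eqref{sob} gives \eqref{trace} with $s$ replaced by $0$ and $N$ by any integer $q>d/2$.

By the second formula in \eqref{ad}, derivatives of $\theta_y$ along $K_y$ are restrictions of derivatives of $\theta$ along $\fm\oplus\fn^+$. This gives \eqref{trace} with $s$ replaced by an even integer $2k\geq s$, for $N\ge q+2k$. Interpolation proves \eqref{trace}.

Apply \eqref{trace} to $\widetilde\theta=\int_Me(m)\psi_\eps(m)\,\theta(\,\cdot\,m)\,dm$. Derivatives of order $l$ of $e\psi_\eps$ are $O(\eps^{-l})$ in $L^1(M)$, so interpolation gives $\|(1+\Omega_M)^{s/2}\widetilde\theta\|_N\le C\eps^{-s}\|\theta\|_N$. Together with the bound on $\Lambda_y^{-s}w$, this proves (2).

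(3) Let $\fz$ be the span of $U_d^-,R_{1d},\dots,R_{d-1,d}$. It has dimension $d$, and $\fg=\fh\oplus\fz\oplus\R U_d^+$. We use
\[
(z,Z,r)\longmapsto z\exp(Z)\exp(rU_d^+),\qquad z\in F\Sigma,\quad Z\in\fz,\quad r\in\R,
\]
as coordinates on a tubular neighbourhood of $F\Sigma$. Choose $w_0\in C^\infty(F\Sigma)$ with $\langle w,w_0\rangle=1$. Choose $\kappa\in C_c^\infty(\fz)$ with $\kappa\ge0$ and $\kappa(0)>0$, and a cutoff $\kappa_1$ on $\R$ with small support and $\kappa_1(0)=1$. Set
\[
\theta_\eps=w_0(z)\,\kappa(Z/\eps)\,\kappa_1(r).
\]
All the fields $U_j^+$ are tangent to $\{Z=0\}$, because $N^+$ is abelian. So every stable derivative of $\theta_\eps$ is bounded uniformly in $\eps$, and $\|\theta_\eps\|_N\le C\eps^{d/2}$.

After the substitution $y\to\eps y$,
\[
\langle u[\chi,\psi_\eps],\theta_\eps\rangle=\eps\int_\R\int_\fm\chi(\eps y)\psi_0(Y)\big\langle w,\theta_\eps(\,\cdot\,n_{\eps y}\exp(\eps Y))\big\rangle\,dY\,dy .
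\]
The $Z$-coordinate of $zn_{\eps y}\exp(\eps Y)$ is $\eps yU_d^-+O(\eps)$, so only bounded $y$ contribute. Let $Y_\fz$ be the component of $Y$ in $\fz$. For such $y$, the function $\theta_\eps(\,\cdot\,n_{\eps y}\exp(\eps Y))$ converges in $C^\infty(F\Sigma)$, uniformly in $(y,Y)$, to $\kappa(yU_d^-+Y_\fz)\,w_0$. The double integral thus tends to
\[
\int_\R\int_\fm\psi_0(Y)\,\kappa(yU_d^-+Y_\fz)\,dY\,dy>0 .
\]
Dividing by the bound on $\|\theta_\eps\|_N$ proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Take $N$ large, and take $\chi$ equal to $1$ near $0$ with small support. Put $u_\eps=u[\chi,\psi_\eps]$. By \eqref{act2} and Lemma \ref{hyp}, $u_\eps$ lies in the domain of $P$ in $\cH^N$, and
\[
\|(P-\la)u_\eps\|_{N,N}\le C\eps^{-s},\qquad\|u_\eps\|_{N,N}\ge c\,\eps^{1-d/2}.
\]
Since $s<d/2-1$, the unit vectors $v_\eps=u_\eps/\|u_\eps\|_{N,N}$ satisfy $(P-\la)v_\eps\to0$. The family $u_\eps$ is bounded in $\cD'$ while its norm tends to infinity. So $v_\eps\to0$ in $\cD'$, and therefore weakly in $\cH^N$.

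Hence $P-\la$ is not Fredholm, and the resolvent is not finitely meromorphic near $\la$. By \eqref{crit}, every neighbourhood of $\la=-1-\beta$ contains resonances of infinitely many $M$-types. This conclusion does not involve $N$, so \eqref{crit} gives the last assertion for every $N>1+\beta$. \qed

\begin{thebibliography}{GHW}

\bibitem[CL]{CL} M.~Ceki\'c and T.~Lefeuvre, \emph{Semiclassical analysis on principal bundles}, arXiv:2405.14846.

\bibitem[ChL]{ChL} C.~Chicone and Y.~Latushkin, \emph{Evolution semigroups in dynamical systems and differential equations}, Amer. Math. Soc., 1999.

\bibitem[DM]{DM} L.~Dever and D.~Mili\'cevi\'c, \emph{Ambient prime geodesic theorems on hyperbolic 3-manifolds}, arXiv:2004.11774.

\bibitem[DFG]{DFG} S.~Dyatlov, F.~Faure and C.~Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE \textbf{8} (2015), 923--1000.

\bibitem[DG]{DG} S.~Dyatlov and C.~Guillarmou, \emph{Pollicott--Ruelle resonances for open systems}, Ann. Henri Poincar\'e \textbf{17} (2016), 3089--3146.

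\bibitem[DZ]{DZ} S.~Dyatlov and M.~Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 543--577.

\bibitem[EO]{EO} S.~Edwards and H.~Oh, \emph{Spectral gap and exponential mixing on geometrically finite hyperbolic manifolds}, arXiv:2001.03377.

\bibitem[FS]{FS} F.~Faure and J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011), 325--364.

\bibitem[FT]{FT} F.~Faure and M.~Tsujii, \emph{Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum}, arXiv:2102.11196.

\bibitem[FF]{FF} L.~Flaminio and G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. \textbf{119} (2003), 465--526.

\bibitem[Go]{Go} R.~Goodman, \emph{Analytic and entire vectors for representations of Lie groups}, Trans. Amer. Math. Soc. \textbf{143} (1969), 55--76.

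\bibitem[GL]{GL} S.~Gou\"ezel and C.~Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 189--217.

\bibitem[GHW]{GHW} C.~Guillarmou, J.~Hilgert and T.~Weich, \emph{High frequency limits for invariant Ruelle densities}, Ann. H. Lebesgue \textbf{4} (2021), 81--119.

\bibitem[GK]{GK} C.~Guillarmou and B.~K\"uster, \emph{Spectral theory of the frame flow on hyperbolic 3-manifolds}, with an appendix by C.~Hadfield, arXiv:2005.08387.

\bibitem[KKS]{KKS} D.~Kelmer, O.~Khalil and P.~Sarkar, \emph{Strong spectral gap for geometrically finite hyperbolic manifolds}, arXiv:2603.20552.

\bibitem[KW]{KW} B.~K\"uster and T.~Weich, \emph{Quantum-classical correspondence on associated vector bundles over locally symmetric spaces}, arXiv:1710.04625.

\bibitem[Mi]{Mi} J.~Millson, \emph{A remark on Raghunathan's vanishing theorem}, Topology \textbf{24} (1985), 495--498.

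\bibitem[Mo]{Mo} C.~Moore, \emph{Exponential decay of correlation coefficients for geodesic flows}, Math. Sci. Res. Inst. Publ. \textbf{6} (1987), 163--181.

\bibitem[Ne]{Ne} E.~Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959), 572--615.

\bibitem[NS]{NS} E.~Nelson and W.~F.~Stinespring, \emph{Representation of elliptic operators in an enveloping algebra}, Amer. J. Math. \textbf{81} (1959), 547--560.

\bibitem[Pr]{Pr} J.~Pr\"uss, \emph{On the spectrum of $C_0$-semigroups}, Trans. Amer. Math. Soc. \textbf{284} (1984), 847--857.

\bibitem[Ra]{Ra} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 267--288.

\bibitem[Wu]{Wu} W.~Wu, \emph{Exponential mixing of frame flows in negative curvature}, arXiv:2612.32366.

\end{thebibliography}

\end{document}
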